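# The sharp loss of derivatives under condition (Ψ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that pseudodifferential operators of principal type satisfying the Nirenberg–Treves condition (Ψ) are locally solvable with a loss of $1+\varepsilon$ derivatives, for every $\varepsilon>0$. The best previous loss was $3/2$, and a loss of $1$ is known to be false in general. The result also holds for systems of principal type with constant characteristics.

## 1. Results

Spectral instability of semiclassical operators [DSZ, D08] and local solvability are governed by the same geometry. A symbol $p$ satisfies condition (Ψ) if, for every $e\ne0$, $\operatorname{Im}(ep)$ does not change sign from $-$ to $+$ along the oriented bicharacteristics of $\operatorname{Re}(ep)$. If (Ψ) fails, the adjoint has quasimodes of infinite order and the operator is not solvable [H, §26.4]. If (Ψ) holds, the following is known.

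- The loss is one derivative for differential operators [BF] and in dimension two [L88].
- In general, solvability with loss of one derivative fails (Lerner [L94]).
- Dencker proved solvability with loss $2$, resolving the Nirenberg–Treves conjecture [D06], and then with loss $3/2+\varepsilon$ [D04].
- Lerner obtained the loss $3/2$ [L06]. Dencker extended this to systems with constant characteristics [D11].

Lerner asked for the true loss in [L02]. In [L06, §1.2] he predicted $1+\varepsilon$ and observed that the methods used there are limited to $3/2$. We prove this prediction.

**Theorem 1.** *Let $\mathcal P$ be a properly supported classical pseudodifferential operator of order $m$ on a smooth manifold. Suppose that its principal symbol $p$ satisfies (Ψ) near $x_0$, and that $\partial_\xi p\neq0$ where $p=0$. For every $s\in\mathbb R$ and $\varepsilon>0$ there is a neighborhood of $x_0$ in which $\mathcal Pu=g$ has a solution $u\in H^{s+m-1-\varepsilon}_{\rm loc}$ for every $g\in H^s_{\rm loc}$.*

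*The same holds for a square system if, near each characteristic point over $x_0$, left and right multiplication by elliptic symbols reduces $p$ to $\operatorname{diag}(\lambda\,\mathrm{Id},\mathrm{Id})$, where $\lambda$ satisfies the scalar hypotheses.*

The last hypothesis covers the locally solvable systems of [D11]. By [L94], one cannot take $\varepsilon=0$. Our neighborhood depends on $\varepsilon$.

Write $a\in S(M,L)$ if $|\partial_X^\alpha a|\le C_\alpha ML^{-|\alpha|}$ for $X=(x,\xi)\in\mathbb R^{2n}$. Let $\Lambda\geq1$. Let $f(t,\cdot)\in S(\Lambda,\Lambda^{1/2})$ be real and scalar, and let $r(t,\cdot)\in S(1,\Lambda^{1/2})$ be matrix valued, uniformly and continuously in $t$. Assume
$$f(t,X)>0,\quad t'>t\quad\Longrightarrow\quad f(t',X)\ge0. \tag{$\overline\Psi$}$$
Put $P=\partial_t-f^w-r^w$ and $J=[-T,T]$. Throughout, $u$ is a Lipschitz function of $t$, supported in $J$, with values in $L^2$.

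**Theorem 2.** *For every $\varepsilon>0$ there are $T,C>0$, depending only on $\varepsilon$, the dimensions and the symbol bounds, such that $\|u\|\le C\Lambda^\varepsilon\|Pu\|$ in $L^2(\mathbb R^{1+n})$.*

With $h=1/\Lambda$, this is the lower bound $ch^{1+\varepsilon}$ for $hD_t+if^w(t,x,hD_x)+hr^w$, in place of $ch^{3/2}$. In the terminology of [D08], localized quasimodes therefore cannot produce pseudospectrum of any index greater than $1$ under $(\overline\Psi)$.

Both theorems follow from a local estimate.

**Proposition 3.** *Let $\chi,\tilde\chi$ be fixed real $C_c^\infty$ functions of $X/\Lambda^{1/2}$, with $\tilde\chi=1$ near $\operatorname{supp}\chi$. There is $C_0$ such that, for $\varepsilon>0$, $T\le T_0(\varepsilon)$ and $\Lambda\ge\Lambda_0(\varepsilon,T)$,*
$$\|\chi^wu\|^2\le C_0T\|u\|^2+\Lambda^\varepsilon\|\tilde\chi^wPu\|^2+\Lambda^{-1}\|Pu\|^2 .$$

We use the Dencker–Lerner theory twice. First we apply it in phase space cells whose large parameter is only $\Lambda^\kappa$, with $\kappa$ small. Combined with holomorphic weights that preserve $(\overline\Psi)$, it gives a maximum principle for the logarithmic size of a quasimode (§3). This confines quasimodes to a thin set, the *core* (§4). On the core, the Dencker–Lerner multiplier has effective size $\Lambda^{-1/2+C\kappa}$, which cancels the extra half derivative (§5). Rescaling to polynomial models is an idea from the theory of subelliptic operators [H, Ch. 27].

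## 2. Tools

We fix a small $\kappa>0$ and set $K=\Lambda^\kappa$. Then we take $T$ small, and finally $\Lambda$ large depending on $\kappa,T$. Implicit constants may depend on $\kappa$, but not on $T,\Lambda$. **The exponent $C$ in $K^C$ depends only on $n$**, and may change from line to line. Put
$$\|u\|_*=\sup_t\|u(t)\|+\int(\|\partial_tu\|+\|Pu\|)\,dt\lesssim\Lambda(\|u\|+\|Pu\|).$$
An error is *negligible* if it is $O(\Lambda^{-\infty})\|u\|_*$. We write $H_ab=\{a,b\}=a_\xi b_x-a_xb_\xi$.

### Wave packets

Let $\phi_X$ be the normalized Gaussian wave packet at $X$, and set
$$\mathcal Wu(X)=\langle u,\phi_X\rangle,\qquad \theta^{\rm Wick}u=(2\pi)^{-n}\int\theta(X)\mathcal Wu(X)\phi_X\,dX .$$
We use the standard Weyl, Wick and Fourier integral calculus [L10, Z]. A function is *microlocalized* in a set if its transform is negligible outside the $K^{1/3}$-neighborhood of that set.

If $|\partial^\alpha p|\le C_\alpha A$ for $|\alpha|\ge2$, and $\theta$ is scalar, bounded and Lipschitz, then
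$$\|p^w-p^{\rm Wick}\|\lesssim A,\qquad \|[p^w,\theta^{\rm Wick}]\|\lesssim\|H_p\theta\|_\infty+A\|\theta\|_\infty. \tag{2.1}$$
For the second bound, expand $p$ at $X$ in its commutator with the projection onto $\phi_X$. The linear term gives $H_p\theta$ after integration by parts. Schur's test bounds the remainder.

### The Dencker–Lerner estimates

Let $\operatorname{Op}$ denote $h$-Weyl quantization.

**Fact A.** *For each bounded interval $I$ there are $\delta,N_1$ with the following property. Let $G(t,Y)$ be real and satisfy $(\overline\Psi)$. Suppose that $G$ and the matrix symbol $r$ are measurable in $t$, smooth and compactly supported in $Y$, with $C^{N_1}_Y$ norms at most $\delta$. Let $\|R(t)\|\le h^{3/4}$. Then, for small $h$ and $v$ supported in $I$,*
$$\sup_t\|v\|\lesssim h^{-3}\int\|g\|\,dt,\qquad g=(\partial_t-h^{-1}\operatorname{Op}G-\operatorname{Op}r-R)v .$$

Indeed, after rescaling time, [D11, Proposition 3.6] gives operators $B(t)=O(h^{-1/2})$ with
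$$h^{1/2}(\|Bv\|^2+\|v\|^2)\lesssim|\langle g+Rv,Bv\rangle|.$$
The constants involve finitely many seminorms. Absorbing $R$ gives $\|v\|^2\lesssim h^{-1}\|g\|_{L^1L^2}\sup_t\|v\|$. The equation gives $\sup_t\|v\|\lesssim\|g\|_{L^1L^2}+h^{-1}\|v\|$. These two bounds prove Fact A.

We also need the explicit multiplier from [D11, §§5–6], in particular Definitions 5.1, 5.3, 5.7 and Proposition 5.11. Its weight comes from [L06]. Set
$$X_+(t)=\bigcup_{t'\le t}\{f(t')>0\},\qquad X_-(t)=\bigcup_{t'\ge t}\{f(t')<0\}.$$
Let $\delta_0(t,X)$ be the distance to the complement of $X_+(t)\cup X_-(t)$, truncated at $\Lambda^{1/2}$, with sign $\pm$ on $X_\pm(t)$. It is nondecreasing in $t$. Define
$$H^{-1/2}=1+|\delta_0|+\frac{|f'|}{|f''|+\Lambda^{-1/4}|f'|^{1/2}+\Lambda^{-1/2}},$$
$$\mathfrak m(t)=\inf_{t_1\le t\le t_2}\Big(\delta_0(t_2)-\delta_0(t_1)+\tfrac12\max_{i=1,2} H^{1/2}(t_i)\langle\delta_0(t_i)\rangle^2\Big)\gtrsim\Lambda^{-1/2}.$$

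**Fact B.** *There is a real function $\beta=O(\Lambda^{1/2})$ on $J\times\mathbb R^{2n}$, Lipschitz in $X$ uniformly in $t,T,\Lambda$, such that*
$$|\beta-\delta_0|\le\mathfrak m,\qquad \partial_t\beta\ge\mathfrak m/2T,\qquad \operatorname{Re}(f^w\beta^{\rm Wick})\ge-C\mathfrak m^{\rm Wick}.$$

Integration by parts then gives, for small $T$ and $v$ supported in $J$,
$$\|v\|^2\le CT\Lambda^{1/2}\big|\operatorname{Re}\langle(\partial_t-f^w)v,\beta^{\rm Wick}v\rangle\big|. \tag{2.2}$$

### Polynomials along polynomial flows

For a polynomial $w(s)$, put $\|w\|=\int_{-1}^1|w|\,ds$. The next lemma uses a standard Noetherian argument; compare [NY].

**Lemma 2.1.** *Given $d_0$ and the dimension, there is $d\geq1$ with the following property. Let $p$ be a polynomial and $\mathcal V$ a polynomial vector field, both of degree at most $d_0$. Let $Y$ and the coefficients of $\mathcal V$ range over bounded sets. If $w$ is the Taylor polynomial of degree $d$ of $s\mapsto p(e^{\delta s\mathcal V}Y)$, then, for small $\delta$,*
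$$p(e^{\delta s\mathcal V}Y)=w(s)+O_R(\delta\|w\|),\qquad s\in\mathbb C,\ |s|\le R.$$

*Proof.* Each $\mathcal V^jp(Y)$ is a linear form in $p$ whose coefficients are polynomials in $(\mathcal V,Y)$. These forms generate a finitely generated module. Hence, for some $d$, $\mathcal V^{d+1}p=\sum_{j\le d}c_j(\mathcal V,Y)\mathcal V^jp$ with polynomial $c_j$.

Thus $p(e^{\sigma\mathcal V}Y)=\sum a_j\sigma^j$ solves a linear equation of order $d+1$ with bounded holomorphic coefficients on a fixed disc. It follows that $|a_j|\le C^j\max_{i\le d}|a_i|$ for $j>d$. Put $\sigma=\delta s$ and sum over $j>d$. ∎

## 3. A Liouville theorem

Write $Y=(s,k,y)$, where $k$ is dual to $s$ and $y\in\mathbb R^{2n-2}$. Consider sequences $h=h_\nu\to0$, $v_\nu$, and
$$P_\nu=\partial_t-h^{-1}\operatorname{Op}G_\nu-\operatorname{Op}r_\nu .$$
The symbols need only be defined on each compact set for large $\nu$. They are cut off away from the set under consideration. We assume:

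**(A1)** $G_\nu$ is real and satisfies $(\overline\Psi)$. Locally in $L^\infty_tC^\infty_Y$, we have $r_\nu\to0$ and $G_\nu=G^0_\nu+O(h)$. Here $G^0_\nu$ is holomorphic in $Y$. There is a constant $C$ such that, on each compact subset of $\mathbb R\times\mathbb C^{2n}$, eventually $|G_\nu^0|\le C(1+|k|+|y|+|s|^d)$.

**(A2)** For each $Y$, $G^0_\nu$ converges locally weak-* in $t$ to
$$G=a(t)k+w(t,s).$$
Here $a\ge0$, $w$ is a polynomial of degree at most $d$, and $G$ satisfies $(\overline\Psi)$ outside a null set of times. On a closed interval $\mathcal I\ni0$, possibly unbounded, $a+\|w\|\ge c>0$ almost everywhere. Outside $\mathcal I$ we have $G=0$, and $v_\nu$ eventually vanishes on each compact set of times there.

**(A3)** For some $N$, $\sup\|v_\nu\|+\int\|\partial_tv_\nu\|\,dt\le h^{-N}$. For each $\varphi\in C^\infty_c$, $\int\|\operatorname{Op}(\varphi)P_\nu v_\nu\|\,dt=O(1)$ on bounded intervals.

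Let $\mathcal W_h$ be the pairing with normalized semiclassical Gaussians, and set
$$\psi(t,Y)=\limsup_{\nu\to\infty,\ (t',Y')\to(t,Y)}\frac{\log|\mathcal W_hv_\nu(t',Y')|}{\log(1/h)},\qquad \tau(t)=\int_0^ta .$$
Then $\psi\le N$, and $\psi=-\infty$ for $t\notin\mathcal I$.

**Proposition 3.1.** *Assume one of the following:*

*(a) $a=0$, and $w$ is independent of $s$.*

*(b) $(t-t_1)w\ge0$ for some $t_1\in\mathbb R$, and either $w$ is independent of $s$ or $\tau$ takes both signs.*

*Then $\psi(0,0,k_0,0)\le 2n+12$, unless*
$$\tau(\mathbb R)=\mathbb R,\qquad w=0,\qquad k_0=0. \tag{3.1}$$

The essential point is that the bound depends on neither $N$ nor $d$.

### The maximum principle

Let $\mathcal L=\partial_t+iH_G$, and define
$$z=\tau(t)+is,\qquad \Gamma(t,s)=\int_0^tw\big(t',s+i(\tau(t')-\tau(t))\big)\,dt',\qquad \zeta=k+i\partial_s\Gamma .$$
Then $\mathcal Lz=\mathcal L\zeta=\mathcal Ly=0$, and $\mathcal L\Gamma=w=G-k\partial_kG$.

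A *weight* is a function $\Phi=g(z,\zeta,y)+\Theta$, where $g$ is holomorphic near the values considered and $\Theta$ is the solution, entire in $Y$, of
$$\mathcal L\Theta=c(t,Y)G+c_0k\partial_kG,\qquad\Theta|_{t=0}=0. \tag{3.2}$$
Here $c_0\in\mathbb R$, and $c$ is a real polynomial in $Y$ with bounded measurable coefficients. Real multiples of $\Gamma$ are weights. We also allow a multivalued term $-\delta\log(z-z_1)$, with $\delta>0$, away from $z_1$.

**Lemma 3.2.** *Let $\mathcal D\subset\mathbb R^2_{t,s}$ be compact, and let $\Phi$ be a weight with $\operatorname{Re}\Phi\le0$ on $\mathcal D\times\mathbb R^{2n-1}$. On this set,*
$$\psi+\operatorname{Re}\Phi\le C_1+M,\qquad C_1=n+5,\quad M=\max\Big(0,\sup_{\partial\mathcal D\times\mathbb R^{2n-1}}(\psi+\operatorname{Re}\Phi)\Big).$$

*Proof.* Fix an interior point. Add $-\delta'(\zeta^2+\sum y_j^2)$ to $\Phi$. Since $\zeta-k$ is bounded over $\mathcal D$, for small $\delta'$ the added real part is at most $1/4$ everywhere and at least $-1/4$ at our point. It is at most $-N$ when $|(k,y)|\ge R$, for some $R$. Set $\mathcal D'=\mathcal D\times\{|(k,y)|\le R\}$.

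The holomorphic flows of $iH_{G^0_\nu}$ converge locally uniformly to the flow of $iH_G$, which is complete by the formulas above. This follows from Arzelà–Ascoli, weak convergence and uniqueness. Define $z_\nu,\zeta_\nu,y_\nu,\Theta_\nu$ by the same initial data and transport equations, with $G_\nu^0$ in place of $G$. We obtain $\Phi_\nu\to\Phi$ near $\mathcal D'$, with all $Y$-derivatives.

Take $\ell=\log(1/h)+O(1)$. If a logarithmic term is present, choose $\ell\delta\in\mathbb Z$, so that $e^{\ell\Phi_\nu}$ is single valued. By the definition of $\psi$,
$$|e^{\ell\Phi_\nu}\mathcal W_hv_\nu|\le h^{-M-1/2}$$
in a fixed neighborhood of $\partial\mathcal D'$, for large $\nu$. Choose $\varphi\in C_c^\infty(\operatorname{int}\mathcal D')$, equal to $1$ near our point, with $d\varphi$ supported in that neighborhood. Put
$$E=\operatorname{Op}(\varphi e^{\ell\Phi_\nu}),\qquad \widehat G=(1+h\ell c)\,G_\nu\big(t,s,(1+h\ell c_0)k,y\big).$$
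The symbol $\widehat G$ satisfies $(\overline\Psi)$ exactly: we have multiplied by a positive function and made a change of variables independent of $t$. Let $\widehat P$ be $P_\nu$ with $G_\nu$ replaced by $\widehat G$.

The functions $e^{\pm\ell\Phi_\nu}$ are bounded by a power of $1/h$, and each derivative costs a factor $\ell$. The composition formula is therefore valid modulo $O(h^\infty)$. By (3.2), the leading terms cancel in
$$\widehat PE-EP_\nu=\operatorname{Op}\big(e^{\ell\Phi_\nu}(h\varphi e_1+e_2)\big)+O(h^\infty).$$
Each derivative of $e_1,e_2$ is bounded by a power of $\ell$, and $e_2$ is supported in $\operatorname{supp}d\varphi$. Solving successively in powers of $h$, we can write the $e_1$ term as $R_\nu E$, up to changing $e_2$. Here $\|R_\nu\|\le h\ell^{O(1)}$. Consequently
$$\int\|(\widehat P-R_\nu)Ev_\nu\|\,dt\lesssim h^{-M-n/2-1}.$$

To apply Fact A, dilate $(s,k,y)=(S\tilde s,A\tilde k/S,A^{1/2}\tilde y)$. This replaces $h,\widehat G$ by $h/A,\widehat G/A$. Choose first $S$ and then $A\gg S^d$ large. The new unit ball contains the $Y$-projection of $\mathcal D'$. By (A1) and Cauchy's inequalities, $\widehat G/A$ is as small as required on the ball of radius $2$. A nonnegative cutoff preserves $(\overline\Psi)$.

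Fact A now gives $\sup\|Ev_\nu\|\lesssim h^{-M-n/2-4}$. Near our point, $E$ has a parametrix with leading symbol $e^{-\ell\Phi_\nu}$. Applying it proves the lemma. ∎

### Proof of Proposition 3.1

In case (a), take $\Phi=z^2-\big|\int_0^t|w|\,dt'\big|$ on a large square. This is a weight, with $c=-\operatorname{sgn}(tw)$. At each boundary point, either $\psi=-\infty$ or $\operatorname{Re}\Phi\le-N$. Lemma 3.2 gives the result. We now assume (b).

**Case 1: $\tau(\mathbb R)=\mathbb R$.** If $a(t)=0$, then $G(t,s,\cdot)$ is a nonzero constant for some $s$. Condition $(\overline\Psi)$ then forces $a=0$ at all later times or at all earlier times. Hence $a>0$ almost everywhere, and we can use $z$ as a coordinate. Also $V=w/a$ is nondecreasing in $t$, by $(\overline\Psi)$.

Suppose $w=0$ and $k_0\ne0$. Apply Lemma 3.2 on $\{|\tau|\le1,\ |s|\le R\}$ to
$$\Phi=z^2-1-A(k-k_0)^2-A|\tau|k^2 .$$
For large $A,R$, its real part is at most $-N$ on the boundary. This gives the bound $C_1+1$.

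Suppose $w\neq0$. The sign condition shows that $V$ depends on $t$. Thus $\Delta_{\tau,s}\operatorname{Re}\Gamma=\partial_\tau V$ is a nonzero positive measure, and $-\operatorname{Re}\Gamma$ is not subharmonic.

It follows that, for some polynomial $g$, $\operatorname{Re}(g-\Gamma)$ has a strict local maximum, equal to $0$, at a point $z_1$. To see this, take a harmonic polynomial for which the maximum principle fails on a disc. Add $\delta|z|^2$, choose an interior maximum point $z_1$, and subtract $\delta|z-z_1|^2$.

Use the weight $A(g-\Gamma)$ on a small disc about $z_1$, with $A$ large. We obtain $\psi\le C_1+1$ for $|z-z_1|\le r_1$, for some $r_1>0$ and all $k,y$.

If $|z_1|>r_1$, apply Lemma 3.2 again, with $-\delta\log((z-z_1)/r_1)$ on $r_1\le|z-z_1|\le R$. Taking first $\delta$ small and then $R$ large gives $\psi\le2C_1+2$ at $z=0$.

**Case 2: $\tau(\mathbb R)\ne\mathbb R$.** Put $\tau_-=\inf\tau$ and $\tau_+=\sup\tau$. We assume $\tau_+<\infty$, the other case being symmetric.

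Call an end of $\mathcal I$ *damped* if it is infinite and the corresponding $\tau_\pm$ is finite. At a damped end, $\int\|w\|\,dt$ diverges. Choose $t_j^\pm\to\pm\infty$ there with $|\int_0^{t_j^\pm}\|w\|\,dt|=j$. By the sign condition, along a subsequence,
$$j^{-1}\int_0^{t_j^\pm}w(t,s)\,dt\longrightarrow p_\pm(s),\qquad p_\pm\ge0,\quad\|p_\pm\|=1 .$$
Define
$$g(z)=-\delta(\tau_++1-z)^{1/2}-(N+1)\sum\frac{\delta}{\delta\pm(\tau_\pm+i\sigma-z)},$$
where the sum runs over the damped ends and the real zeros $\sigma$ of $p_\pm$.

If this sum is nonempty, $w$ depends on $s$, so $\tau_-<0<\tau_+$. We can therefore fix $\delta$ with $\operatorname{Re}g(0)\ge-1$. In the closed strip, $\operatorname{Re}g\le0$. Moreover $\operatorname{Re}g\le-N$ near each $\tau_\pm+i\sigma$, and for $|z|\ge R$ if $R$ is large. Choose $A$ so that, at the damped ends,
$$\operatorname{Re}g(\tau_\pm+is)-Ap_\pm(s)\le-N\qquad(|s|\le R).$$

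At an end that is not damped, take $t_j^\pm$ independent of $j$, either outside $\mathcal I$ or with $|\tau(t_j^\pm)|\ge R$. Since $\tau$ converges at damped ends,
$$\Gamma(t,s)=\int_0^tw(t',s)\,dt'+o(j)$$
uniformly on $\mathcal D=[t_j^-,t_j^+]\times[-R,R]$. The integral is bounded below, by the sign condition.

For large $j$, the weight $\Phi=g-A\Gamma/j-1$ therefore satisfies $\operatorname{Re}\Phi\le0$ on $\mathcal D$ and $\psi+\operatorname{Re}\Phi\le0$ on its boundary. Lemma 3.2 gives $\psi\le C_1+2$ at $t=s=0$. ∎

## 4. The estimate away from the core

Fix $t_0\in J$. All estimates in this section are uniform in $t_0$.

### Frames and good points

A *scale* is a number $\rho=2^jK^{1/2}\le\Lambda^{1/2}/K$, with $j\ge0$ an integer. Let $\rho_*$ be the largest scale. For each scale, fix a family of balls $b=B(X_b,\rho)$ of bounded overlap whose concentric halves cover $\mathbb R^{2n}$. Put
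$$L=T^{-1/2}\rho,\qquad n_b(t)=|\nabla f(t,X_b)|.$$
Call $b$ *admissible* if there is an interval $I_b=[t^-,t^+]\subset J$ with
$$\int_{t^-}^{t_0}n_b=\int_{t_0}^{t^+}n_b=\rho .$$
We take the smallest such interval. There is then a first time $t_b\ge t_0$ with $n_b(t_b)\ge L$, and
$$\int_{t_0}^{t_b}n_b\le2T^{1/2}\rho. \tag{4.1}$$

Let $f_0(t)$ be the Taylor polynomial of $f(t)$ at $X_b$ of degree $d_0=\lceil22/\kappa\rceil$. Since $L\le(\Lambda/K)^{1/2}$, we have $f-f_0\in S(\Lambda^{-10},L)$ on $B(X_b,L)$.

Darboux's theorem gives analytic symplectic coordinates $(x_1,\xi_1,X')$ on $B(X_b,cL)$ in which
$$f_0(t_b)=n_b(t_b)\,\xi_1 .$$
We call them the *frame* of $b$. The coordinate map has isometric differential at $X_b$. After centering and rescaling by $L$, it is uniformly holomorphic on a fixed complex ball. Let $F,F_0$ denote $f,f_0$ in the frame.

Quantize the frame by a bounded Fourier integral operator $U=U_b$, localized in $B(X_b,cL)$ and microlocally unitary on half that ball. Microlocally there, Egorov's theorem gives
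$$U^*P=(\partial_t-F^w-r_1^w)U^*,\qquad r_1(t)\in S(1+n_b(t)/L,L). \tag{4.2}$$

**Definition.** A point $X$ is *good at scale $\rho$* if every ball $b\ni X$ of that scale is admissible and, in its frame,
$$|\xi_1(X)|\le K^{1/2},\qquad \int_{I_b}\sup_{|x_1-x_1(X)|\le\rho}|F(t,x_1,0,X'(X))|\,dt\le K. \tag{4.3}$$
The *core* $\mathcal C(t_0)$ is the set of points that are good at scale $\rho_*$.

Let $X_0\in b$ be good at scale $\rho$, with coordinates $(x_1^0,\xi_1^0,X'_0)$. For a scale $\rho'\le\rho$, define
$$\mathcal G(t,s,k,y)=K^{-1}F\big(t,x_1^0+\rho's,\ Kk/\rho',\ X_0'+K^{1/2}y\big). \tag{4.4}$$
This rescaling turns $F^w$ into $h^{-1}\operatorname{Op}\mathcal G$, with $h=1/K$. Define $\mathcal G^0$ likewise from $F_0$. Let $\mathsf w(t,s)$ be the Taylor polynomial of degree $d$ of $\mathcal G^0(t,s,0,0)$, where $d$ comes from Lemma 2.1. Set
$$\mathsf a(t)=|\nabla F_0(t,x_1^0,0,X_0')|/\rho',\qquad \mu(t)=T^{-1/2}+\mathsf a(t)+\|\mathsf w(t)\| .$$

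**Lemma 4.1.** *For complex $|Y|\le R$ and $T\le T(R)$,*
$$\mathcal G^0=\mathsf a(t)k+\mathsf w(t,s)+O_R(T^{1/4}\mu(t)).$$
*Moreover,*
$$\rho'\mathsf a=(1+O(T^{1/2}))n_b+O(\rho),\qquad \int_{I_b}\|\mathsf w\|\,dt\lesssim1. \tag{4.5}$$

*Proof.* The first part of (4.5) follows from the bounds on $f''$ and on the frame. The chain rule then gives
$$|F_0''|\lesssim1+n_b/L\lesssim T^{1/2}\mu. \tag{4.6}$$
Since $\rho'\ge K^{1/2}$, Taylor's formula yields
$$\mathcal G^0=\mathcal G^0(t,s,0,0)+k\,\partial_k\mathcal G^0(t,0)+y\cdot\partial_y\mathcal G^0(t,s,0,0)+O_R(T^{1/2}\mu).$$
The $x_1$-lines are trajectories of the polynomial Hamilton field of $f_0(t_b)/n_b(t_b)$. Lemma 2.1, with $\delta=\rho'/L\le T^{1/2}$, shows that the first term is $\mathsf w+O_R(T^{1/2}\|\mathsf w\|)$. With (4.3), this also proves the second part of (4.5).

By $(\overline\Psi)$,
$$\pm F_0(t)\ge-\Lambda^{-1}\quad\text{when }\pm(t-t_b)\ge0\text{ and }\pm\xi_1\ge0. \tag{4.7}$$
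Take a point $(s,0,0)$ with $-1\le s\le1$. Apply (4.6), (4.7) and Taylor's formula to displacements of length $K^{1/2}T^{-1/4}$ in the frame, staying in the appropriate half-space. We obtain
$$|\nabla_{x_1,X'}F_0|\lesssim K^{1/2}T^{1/4}\mu,\qquad \partial_{\xi_1}F_0\ge-CK^{1/2}T^{1/4}\mu .$$
Hence $\partial_k\mathcal G^0(t,0)=\mathsf a+O(T^{1/4}\mu)$, and $\partial_y\mathcal G^0(t,s,0,0)=O(T^{1/4}\mu)$ on $[-1,1]$.

The last bound extends to complex $|s|\le R$. For this, apply Lemma 2.1 to $df_0(t)$ along the tangent flow, which is again the flow of a polynomial vector field. ∎

### The pointwise estimate

Let $\phi_Z^{\rho'}$ be the normalized Gaussian packet with width $\rho'K^{-1/2}$ in $x_1$, the reciprocal width in $\xi_1$, and width $1$ in $X'$. Let $\mathcal W^{\rho'}$ be the corresponding transform. Let $B^{\rho'}(Z)$ be the ellipsoid about $Z$ whose semiaxes are $K$ times these widths.

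We say that $Z$ is *close* to $X_0$ if their $x_1$-coordinates differ by at most $\rho'K^{-1/4}$, and their other coordinates by at most $K^{1/4}$.

**Lemma 4.2.** *The estimate*
$$|\mathcal W^{\rho'}U^*u(t_0,Z)|\le K^{2n+13}\Big(\int\|\mathcal W^{\rho'}U^*Pu(t)\|_{L^2(B^{\rho'}(Z))}\,dt+\Lambda^{-n-2}\|u\|_*\Big) \tag{4.8}$$
*holds in both of the following situations.*

*(I) $Z=X_0$ is good at no scale, $U=\mathrm{Id}$, and $\rho'=K^{1/2}$.*

*(II) The largest good scale of $X_0\in b$ is the radius $\rho$ of $b$. Also $U=U_b$, $\rho'\le\rho$, $Z$ is close to $X_0$, and $\rho'|\xi_1(Z)|\le4K$. Unless $\rho'=\rho<\rho_*$, we require in addition $\rho'|\xi_1(Z)|\ge K/2$.*

*Proof.* Otherwise there are counterexamples with $T_\nu\to0$ and $\Lambda_\nu\to\infty$ as fast as we wish. Normalize the parenthesis in (4.8) to be $1$. We pass to subsequences freely.

*Step 1: the limit.* In (II), use (4.4). In (I), use
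$$\mathcal G=K^{-1}f(t,X_0+K^{1/2}Y),\qquad \mu=T^{-1/2}+|\mathcal G(t,0)|+|\nabla\mathcal G(t,0)|.$$
In this case $\mathcal G$ is affine up to $O_R(T^{1/2}\mu)$.

Introduce the new time $\int_{t_0}^t\mu$. Let $G_\nu=\mathcal G/\mu$, and let $v_\nu$ be the rescaled $U^*u$. Extend the symbols and $v_\nu$ by zero outside the image of $J$. Lemma 4.1, (4.2) and (4.6) give (A1) and (A3). Let $G$ be a weak limit, and let $\mathcal I$ be the limit of the images of $J$.

For fixed real $Y$, the function $G_\nu(\cdot,Y)$ changes sign at most once, from $-$ to $+$. We can make the times of these changes converge for a countable dense set of $Y$. By equicontinuity in $Y$, the limit satisfies $(\overline\Psi)$, and
$$|G_\nu(\cdot,Y)|\rightharpoonup|G(\cdot,Y)|\quad\text{for every real }Y. \tag{4.9}$$
The term $T^{-1/2}$ in $\mu$ contributes only $2T^{1/2}$ to the new time. So (4.9) gives $\int_{|Y|\le2}|G|\,dY\ge c$ almost everywhere on $\mathcal I$.

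*Step 2: the hypotheses of Proposition 3.1.* In (I), $G$ is affine in $Y$. Condition $(\overline\Psi)$ forces its nonzero gradients to be positive multiples of a single vector. After a unitary rotation, $G=a(t)k+w(t)$. If $a=0$, we are in case (a). Otherwise choose a nonexceptional time $t_1$ with $a(t_1)>0$, and translate $k$ so that $w(t_1)=0$. Then (b) holds.

In (II), Lemma 4.1 gives $G=ak+w$. Suppose $\rho/\rho'$ stays bounded. By (4.5), $I_b$ stays bounded in the new time, and $\tau$ takes both signs. Then (4.7) gives (b), with $t_1$ the limit of $t_b$.

Suppose instead that $\rho/\rho'\to\infty$. By (4.5), $\mathcal I=\mathbb R$ and $\int\|w\|<\infty$. Hence $\tau(\mathbb R)=\mathbb R$. As in §3, $w/a$ is monotone in $\tau$. It is also integrable in $\tau$, so $w=0$. Again (b) holds.

In every case the rescaled $Z$ tends to a point $(0,k_0,0)$, where $\psi\ge2n+13$ at time $0$. Proposition 3.1 therefore forces (3.1). In (II), this implies $\rho'=\rho<\rho_*$ and $\xi_1(X_0)=o(K^{1/2})$.

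*Step 3: exclusion of (3.1).* Put $\tilde\rho=2\rho$ in (II), and $\tilde\rho=K^{1/2}$ in (I). We show that $X_0$ is good at scale $\tilde\rho$, which is a contradiction.

Let $\tilde b\ni X_0$ be any ball of that scale. Since $\tau(\mathbb R)=\mathbb R$, the ball is admissible for large $\nu$, and $I_{\tilde b}$ stays bounded in the new time. Average $G_\nu$ over a fixed interval before $I_{\tilde b}$ and over one after it. Both averages converge locally uniformly to positive multiples of $k$. By $(\overline\Psi)$, for any $\delta,R>0$, we eventually have
$$\pm f(t_{\tilde b})\ge0\quad\text{on }\{|Y|\le R,\ \pm k\ge\delta\}.$$

The zero set of $f(t_{\tilde b})$ is regular, with curvature $O(T^{1/2}/\tilde\rho)$ before rescaling. The same holds for the hypersurface $\{\tilde\xi_1=0\}$ of the new frame, which lies within $\Lambda^{-9}$ of it. On bounded sets of $Y$, the latter is therefore a graph $k=\gamma(s,y)$, with $\gamma\to0$ and $\partial_y^2\gamma=O(T^{1/2})$. It follows that $\partial_y\gamma\to0$.

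In particular $\tilde\xi_1(X_0)=o(K^{1/2})$, which is the first condition in (4.3).

The curve in the second condition is a characteristic of this graph, so it satisfies $|dy/ds|=|\partial_y\gamma|$. It thus stays in a bounded set of $Y$, with $k\to0$. Since $G=0$ on $k=0$, (4.9) and equicontinuity show that the integral in (4.3) is $o(K)$. ∎

### Summation

Fix a cutoff $0\le\chi_1\le1$, equal to $1$ near $\operatorname{supp}\chi$, and an open set $\Omega$ with
$$\operatorname{supp}\chi_1\subset\Omega\Subset\operatorname{int}\{\tilde\chi=1\}.$$
Both are fixed in the variable $X/\Lambda^{1/2}$. Put
$$\eta=\|\tilde\chi^wPu\|+\Lambda^{-1}(\|u\|+\|Pu\|).$$

**Proposition 4.3.** *For every $t_0$,*
$$\|\mathcal Wu(t_0)\|_{L^2(\Omega\setminus\mathcal C(t_0))}\lesssim K^C\eta. \tag{4.10}$$
*If a ball $b$ of scale $\rho_*$ meets both $\mathcal C(t_0)$ and $\operatorname{supp}\chi_1$, there is $u_b$ such that*
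$$\|\mathcal W(u(t_0)-u_b)\|_{L^2(\frac34b)}\lesssim K^C\eta,\qquad \|u_b\|+\|f(t_b)^wu_b\|\lesssim K^C\|u(t_0)\|. \tag{4.11}$$

*Proof.* We take the $L^2$ norm of (4.8) in $Z$ and use Minkowski's inequality. The ellipsoids have volume $O(K^{2n})$, so this costs only $K^C$. Situation (I) then handles the points that are good at no scale.

Next consider the set $S\subset b\cap\Omega$ of points whose largest good scale is the radius $\rho<\rho_*$ of $b$. Choose $\alpha\in C_c^\infty(-3,3)$, equal to $1$ on $[-2,2]$, and decompose
$$\alpha(\xi_1/K^{1/2})=\alpha(\rho\xi_1/K)+\sum_{\rho'<\rho}\big(\alpha(\rho'\xi_1/K)-\alpha(2\rho'\xi_1/K)\big). \tag{4.12}$$
The left side equals $1$ near $S$. Apply these Fourier multipliers to $U^*u(t_0)$. In the term of scale $\rho'$, expand $U^*u(t_0)$ in the packets $\phi_Z^{\rho'}$, using $\rho'=\rho$ for the first term.

Each multiplier preserves the rapid decay of its packets. So only centers $Z$ satisfying (II) for some $X_0\in S$ contribute nonnegligibly to $\mathcal Wu|_S$. Their coefficients are bounded by (4.8). There are $O(\log\Lambda)$ scales, and the frame domains at each scale have overlap $O(T^{-n})\le K$. Summing squares proves (4.10).

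For (4.11), take $u_b=U\alpha(\rho_*D_{x_1}/K)U^*u(t_0)$. The second bound follows from
$$f(t_b)^wU=n_b(t_b)UD_{x_1}+O(K),\qquad n_b\lesssim K\rho_* .$$

For the first bound, expand the remaining terms of (4.12) as before. Only centers close to a point of $\frac34b$ matter. If such a center is also close to a core point, that point lies in $b$, and (II) applies. At the other centers, $(1_{\mathcal C(t_0)})^{\rm Wick}u$ contributes negligibly, and (4.10) bounds the remaining coefficients in $L^2$. This last argument also handles $1-\alpha(D_{x_1}/K^{1/2})$, because $|\xi_1|\le K^{1/2}$ on $b\cap\mathcal C(t_0)$. ∎

## 5. The estimate on the core

### Geometry

For each $t_0$ and $X_0\in\mathcal C(t_0)\cap\Omega$, choose a ball $b\ni X_0$ of scale $\rho_*$. In its frame, put
$$\mathcal N(X)=\max\Big(\frac{10|x_1-x_1^0|}{\rho_*},\ \frac{|\xi_1|}{K^{1/2}},\ \frac{|X'-X_0'|}{K^{1/2}}\Big).$$
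We call $\mathcal T=\{\mathcal N\le10\}$ a *tube*. It is *active* at time $t$ if $K^2|t-t_0|\le10$. Let $\Sigma=\mathcal T\cap\{\xi_1=0\}$, let $d_\Sigma$ be the signed Euclidean distance to $\{\xi_1=0\}$, and set
$$I'=\Big\{t:\ \Big|\int_{t_0}^tn_b\Big|\le\rho_*/2\Big\}.$$
All active times belong to $I'$, since $n_b\lesssim K\rho_*$.

**Lemma 5.1.** *For $t\in I'$, we have $f(t)=O(K^2)$ on $\Sigma$, and*
$$\beta(t,X)=d_\Sigma(X)+O(K/\rho_*)\quad\text{on }\mathcal T.$$

*Proof.* Use Lemma 4.1 with $\rho'=\rho_*$. By (4.5), $\int_{I_b}\mu\lesssim1$, while $\int\mathsf a\ge1/3$ on each component of $I_b\setminus I'$. So there are times $t_1$ before $I'$ and $t_2$ after $I'$ with $\mu(t_i)\lesssim\mathsf a(t_i)$.

Lemma 4.1 and (4.6) give a constant $R$ such that, on the doubled tube,
$$\partial_{\xi_1}F(t_i)\gtrsim\rho_*,\qquad \pm F(t_i)>0\ \text{ at }\ \xi_1=\pm RK/\rho_* .$$
By $(\overline\Psi)$, $f(t)$ has a zero within $O(K/\rho_*)$ of each point of $\Sigma$. Since $|\nabla f|\lesssim K\rho_*$, this proves the first claim.

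On $\mathcal T$, $\delta_0(t_i)$ is the signed distance to the regular hypersurface $\{f(t_i)=0\}$. Thus $\delta_0(t_i)=d_\Sigma+O(K/\rho_*)$. By monotonicity, the same holds for $\delta_0(t)$. Finally, $H^{1/2}(t_i)\lesssim1/\rho_*$ and $\langle\delta_0(t_i)\rangle^2\lesssim K$. Hence $\mathfrak m(t)\lesssim K/\rho_*$, and Fact B proves the second claim. ∎

Call $p\in S(K^C\Lambda,\rho_*)$ *tame* on a tube if $p=O(K^C)$ on its $\Sigma$.

**Lemma 5.2.** *Let $p,p_1$ be real and tame on a tube.*

*(i) The bracket $\{p,p_1\}$ is tame, and $|H_p\mathcal N|\lesssim K^C$ on the tube.*

*(ii) There is $c\in S(K^C,\rho_*K^{-C})$, independent of the tube, such that $p=cp_1+O(K^C)$ at the points of the tube where $|\nabla p_1|\ge\rho_*/10$.*

*Proof.* The Hessian of $p$ is $O(K^C)$, so $\nabla_{X'}p=O(K^C)$ on $\Sigma$. All derivatives $(\rho_*\partial_{x_1})^jp$ are $O(K^C\Lambda)$. Interpolation with $j\ge1/\kappa$ gives $\partial_{x_1}p=O(K^C/\rho_*)$ on $\Sigma$. Also $\partial_{\xi_1}p=O(K^C\rho_*)$ everywhere. These bounds and the Hessian bound give (i).

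For (ii), let $\mathbf n=\nabla d_\Sigma$. On the tube,
$$p=d_\Sigma\,\partial_{\mathbf n}p+O(K^C),\qquad \nabla p=\mathbf n\,\partial_{\mathbf n}p+O(K^C), \tag{5.1}$$
and likewise for $p_1$. Take $c=\nabla p\cdot\nabla p_1/|\nabla p_1|^2$, smoothly cut off where $|\nabla p_1|\le\rho_*/20$. ∎

The gradient of $f(t)$ may vanish on the core. To obtain a nondegenerate symbol, we average in time. Choose $0\le\varphi\in C_c^\infty(-\frac14,\frac14)$, equal to $1$ on $[-\frac18,\frac18]$, and set
$$q(t,X)=\int_Jf(t',X)\,\omega\,dt',\qquad \omega=\varphi\Big(\rho_*^{-1}\int_t^{t'}\big(|\nabla f(t'',X)|^2+\rho_*^2\big)^{1/2}dt''\Big).$$
We have $\omega\in S(1,\rho_*)$ and $\partial_t\omega\in S(K,\rho_*)$. On an active tube, $|\nabla f|=n_b+O(\rho_*)$, so $\omega$ is supported in $t'\in I'$. By Lemma 5.1, $f(t)$, $q(t)$ and $\partial_tq(t)$ are tame on every active tube.

On $\Sigma$, Lemma 4.1 gives
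$$\partial_{\xi_1}q=\int\omega n_b\,dt'+O(T^{1/4}\rho_*)\ge\rho_*/5 .$$
By the Hessian bound, $|\nabla q|\ge\rho_*/10$ throughout the tube. Lemma 5.1 and (5.1) now give
$$\Lambda^{1/2}\beta=\frac{\Lambda^{1/2}}{|\nabla q|}\,q+O(K^C)\quad\text{on active tubes}. \tag{5.2}$$

Define
$$\sigma(t,X)=\min\Big(8,\ \inf_{\mathcal T\ni X}\max\big(K^2|t-t_0|,\mathcal N(X)\big)\Big).$$
Then $\sigma\le1$ on $\mathcal C(t)\cap\Omega$. Infima preserve Lipschitz bounds along flows. Therefore
$$|\nabla\sigma|\lesssim K^{-1/2},\qquad |\partial_t\sigma|+|H_f\sigma|+|H_q\sigma|\lesssim K^C. \tag{5.3}$$

For $c\in S(K^C,\rho_*K^{-C})$, the calculus gives $(cq)^{\rm Wick}=c^wq^w+O(K^C)$. Also
$$[P,q^w]=(\partial_tq+i\{f,q\})^w+O(K^C).$$
Using Lemma 5.2, (5.2) and (2.1), we conclude that at each time
$$\|[P,q^w]v\|+\Lambda^{1/2}\|\beta^{\rm Wick}v\|\lesssim K^C(\|q^wv\|+\|v\|), \tag{5.4}$$
up to negligible errors, whenever $v$ is microlocalized in $\{\sigma\le4\}$.

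### Modifying the quasimode

Let $0\le\vartheta\le1$ be smooth, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Set
$$\theta=\chi_1\vartheta(\sigma),\qquad u_1=\theta^{\rm Wick}u,\qquad v=(1+iq^w/M)^{-1}u_1,\qquad e=\eta+\|u\|/M .$$
Here $M=K^{C'}$, with $C'$ a large constant depending only on $n$. The exponents $C$ below do not depend on $C'$. Since $q$ is real, $\|v(t)\|\le\|u(t)\|$.

**Lemma 5.3.** *Let $\chi_2\in S(1,\Lambda^{1/2})$ be a matrix symbol supported in $\operatorname{supp}\chi$. Then, in $L^2(\mathbb R^{1+n})$,*
$$\|\chi^w(u-v)\|+\|\chi_2^wPv\|\lesssim K^Ce,\qquad \Lambda^{1/2}\|\beta^{\rm Wick}\chi_2^wv\|\lesssim K^CMe .$$

*Proof.* *Step 1: the cutoff.* By (2.1) and (5.3), $[P,\theta^{\rm Wick}]=O(K^C)$. At each time, split $u$ using the Wick quantizations of the indicators of $\mathcal C(t)\cap\Omega$, $\Omega\setminus\mathcal C(t)$ and $\Omega^c$.

Near the first set, $\theta=\chi_1$. The second piece is controlled by (4.10). The third contributes negligibly. Hence
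$$\|u_1-\chi_1^{\rm Wick}u\|\lesssim K^C\eta,\qquad Pu_1=g_1+g_2,\quad\|g_1\|\lesssim K^C\eta, \tag{5.5}$$
where $g_2$ is microlocalized in $\operatorname{supp}d\chi_1$.

*Step 2: localization of the resolvent.* Take finitely many nested cutoffs $\omega_j(\sigma)$, vanishing near $\sigma\le3$ and equal to $1$ for $\sigma\ge4$, with $\omega_j=1$ near $\operatorname{supp}\omega_{j+1}$. Commuting them through $(1+iq^w/M)v=u_1$ gives
$$\|\omega_{j+1}^{\rm Wick}v\|\lesssim K^CM^{-1}\|\omega_j^{\rm Wick}v\|+\text{negligible terms}.$$
The number of cutoffs is arbitrary, so $v$ is microlocalized in $\{\sigma\le4\}$. The same argument, with cutoffs in $S(1,\Lambda^{1/2})$, shows that $\chi_2^w(1+iq^w/M)^{-1}g_2$ is negligible.

*Step 3: the size of $q^wv$.* Fix $t$. Take a partition of unity $\varphi_b\in S(1,\rho_*)$ subordinate to the balls $\frac34b$ of scale $\rho_*$. The sum $u_1=\sum(\theta\varphi_b)^{\rm Wick}u$ has $O(K^{2n})$ terms.

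Apply Proposition 4.3 at time $t$. If $b$ misses the core, its term is $O(K^C\eta)$. Otherwise the term equals $\tilde u_b+O(K^C\eta)$, where $\tilde u_b=(\theta\varphi_b)^{\rm Wick}u_b$.

By (4.1), $t_b$ belongs to the interval $I'$ of every active tube meeting $b$. Indeed, moving the center by $O(\rho_*)$ changes $\int|\nabla f|\,dt$ by only $O(T\rho_*)$. Thus $f(t_b)$ is tame on these tubes. Lemma 5.2(i), (2.1) and (4.11) give $\|f(t_b)^w\tilde u_b\|\lesssim K^C\|u(t)\|$.

Since $|\nabla f(t_b)|\ge\rho_*$ on $b$, Lemma 5.2(ii), with $p=q$ and $p_1=f(t_b)$, gives the same bound for $q^w\tilde u_b$. Finally, $\|q^w(1+iq^w/M)^{-1}\|\le M$. Summing over $b$ and integrating in time, we obtain
$$\|q^wv\|+\|v\|\lesssim K^C(\|u\|+M\eta)=K^CMe. \tag{5.6}$$

*Step 4: conclusion.* We have
$$u_1-v=\frac iMq^wv,\qquad (1+iq^w/M)Pv=Pu_1-\frac iM[P,q^w]v .$$
With Step 2 and (5.4)–(5.6), these prove the first assertion. The second follows from (5.4), (5.6), and the bound $[\beta^{\rm Wick},\chi_2^w]=O(\Lambda^{-1/2})$ given by (2.1). ∎

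### The lower order term

Before applying (2.2), we make the lower order term skew-Hermitian. We use the local construction behind the universal connections of Narasimhan and Ramanan [NR].

**Lemma 5.4.** *There is a rectangular matrix symbol $A$, with $A,\partial_tA\in S(1,\Lambda^{1/2})$ and $A^*A\ge c>0$, such that*
$$A^*(\partial_tA+iH_fA+Ar)$$
*is skew-Hermitian. The bounds are independent of $\kappa$ and $T$.*

*Proof.* Solve $\partial_tE+Er=0$ with $E(0)=\mathrm{Id}$. Put $Y=X/\Lambda^{1/2}$, and let $\Pi_l$ be a real basis of the Hermitian matrices. Write minus the Hermitian part of $i(d_XE)E^{-1}$ as $\sum\alpha_{jl}\Pi_l\,dY_j$.

Let $n_0$ be the number of pairs $(j,l)$. For a large constant $\lambda$, let $A_1$ be the column of blocks
$$\Big(\frac1{2n_0}\pm\frac{\alpha_{jl}}{2\lambda}\Big)^{1/2}\exp(\mp i\lambda Y_j\Pi_l).$$
Then $A_1^*A_1=\mathrm{Id}$ and $iA_1^*d_XA_1=\sum\alpha_{jl}\Pi_l\,dY_j$. For $A=A_1E$, the expression in the lemma equals
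$$E^*\big(A_1^*\partial_tA_1+iA_1^*H_fA_1+i(H_fE)E^{-1}\big)E,$$
which is skew-Hermitian. ∎

### Proof of Proposition 3

Apply (2.2) to $(\chi A)^wv$. The calculus gives
$$(\partial_t-f^w)(\chi A)^wv=(\chi A)^wPv+Z^wv+O(\Lambda^{-1})v,$$
where
$$Z=\chi(\partial_tA+iH_fA+Ar)+i(H_f\chi)A .$$
The symbol $(\chi A)^*Z$ is skew-Hermitian. The operator $\beta^{\rm Wick}$ is self-adjoint, has norm $O(\Lambda^{1/2})$, and commutes with Weyl operators in $S(1,\Lambda^{1/2})$ up to $O(\Lambda^{-1/2})$. Therefore
$$\big|\operatorname{Re}\langle Z^wv,\beta^{\rm Wick}(\chi A)^wv\rangle\big|\le C\Lambda^{-1/2}\|v\|^2,$$
with $C$ independent of $\kappa$ and $T$. The $O(\Lambda^{-1})$ term obeys the same bound.

Using $A^*A\ge c$ and Lemma 5.3, we conclude that
$$\|\chi^wu\|^2\le CT\|u\|^2+O\big(K^CMe^2+\Lambda^{-1}\|u\|^2\big),$$
where the first constant is independent of $\kappa$ and $T$.

Now $Me^2\le2M\eta^2+2\|u\|^2/M$. Choose $C'$ larger than all the exponents $C$ above. For large $\Lambda$, the terms involving $\|u\|^2$ in the error are at most $T\|u\|^2$. Finally, choose $\kappa$ so small that $(C+C')\kappa<\min(\varepsilon,1)$. This proves Proposition 3. ∎

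## 6. Proofs of the theorems

**Theorem 2.** Take a partition $\sum\chi_j^2=1$ by lattice translates at scale $\Lambda^{1/2}$. Apply Proposition 3 to $\hat\chi_j^wu$, where $\hat\chi_j=1$ near $\operatorname{supp}\tilde\chi_j$. Summing gives
$$\|u\|^2\le C(T+\Lambda^{-1})\|u\|^2+C\Lambda^\varepsilon\|Pu\|^2 .$$
For small $T$ and large $\Lambda$, the first term is absorbed. For bounded $\Lambda$, Gronwall's inequality gives the estimate. ∎

**Theorem 1.** Work in local coordinates, with $\varepsilon<1/2$. For a test function $v$ supported near $x_0$, put
$$u=\langle D\rangle^{-s}v,\qquad \mathcal Q=\langle D\rangle^{1-m-s}\mathcal P^*\langle D\rangle^s .$$

We use the standard microlocal normal form [H, §§21.3, 26.4; L06, §4; D11, §4]. Near each characteristic point over $x_0$, elliptic factors and Fourier integral operators reduce $\mathcal Q$ to an elliptic block and a block
$$P=\partial_t-f^w(t,x,D_x)-r^w(t,x,D_x).$$
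Here $f\in S^1_{1,0}$ is real, scalar and satisfies $(\overline\Psi)$, and $r\in S^0_{1,0}$. Because $\partial_\xi\lambda\ne0$, we can take for $t$ a base coordinate vanishing at $x_0$, preserved by the canonical transformation.

On $|\xi|\sim\Lambda$, a cutoff and a symplectic dilation put $P$ in the setting of Proposition 3. Sum over dyadic $\Lambda$, as in the preceding proof. For conic cutoffs $\chi,\tilde\chi$ in $(x,\xi)$, and $u'$ supported in $|t|\le T$, we get
$$\|\chi^wu'\|^2\le CT\|u'\|^2+C_T\Big(\|\langle D_x\rangle^\varepsilon\tilde\chi^wPu'\|^2+\|\langle D_x\rangle^{-1/2}Pu'\|^2+\|\langle D_x\rangle^{-1/2}u'\|^2\Big).$$

Take for $u'$ the transform of $u$, cut off first to a fixed conic neighborhood of the characteristic point and then to $|t|\le T$. If $\operatorname{supp}v$ is small enough depending on $T$, the second cutoff changes $u'$ only by a smoothing operator applied to $v$. If $\operatorname{supp}\tilde\chi$ is small, the commutator with the first cutoff meets it only where the variable dual to $t$ is comparable to $|\xi|$. There $P$ is elliptic.

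We thus obtain an operator $\mathcal X$ of order $0$, elliptic at the point and independent of $T$, with
$$\|\mathcal Xu\|^2\le CT\|u\|^2+C_T\big(\|\mathcal Qu\|_{H^\varepsilon}^2+\|u\|_{H^{-1/2}}^2\big).$$
At noncharacteristic points this follows from ellipticity. Sum over a finite cover of the cosphere at $x_0$, and fix $T$ small. For $v$ supported sufficiently near $x_0$, this yields
$$\|v\|_{H^{-s}}\lesssim\|\mathcal P^*v\|_{H^{1+\varepsilon-m-s}}+\|v\|_{H^{-s-1/2}} .$$

The last term can be dropped after shrinking the support. Otherwise, compactness gives a nonzero distribution $v$ supported at $x_0$ with $\mathcal P^*v=0$. Its Fourier transform, centered at $x_0$, is a polynomial whose leading part is annihilated by $p^*(x_0,\xi)$. This is impossible, because $p(x_0,\xi)$ is invertible for a dense set of $\xi$.

The resulting estimate and the Hahn–Banach theorem give a solution in $H^{s+m-1-\varepsilon}$. ∎
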